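\documentclass[a4paper]{article}
\usepackage{microtype}
\usepackage{fullpage}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{xspace}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\UST}{\textsc{Universal Stochastic Steiner Tree}\xspace}
\newcommand{\USC}{\textsc{Universal Stochastic Set Cover}\xspace}
\newcommand{\SND}{\textsc{Single-Sink Submodular Network Design}\xspace}
\newcommand{\LA}{\textsc{List Allocation}\xspace}
\newcommand{\LC}{\textsc{Label Cover}\xspace}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mP}{\mathbb{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\core}{\mathrm{core}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\sm}{\setminus}

\title{Routing in the Dark: Polylogarithmic Hardness\\ for Single-Sink Submodular Network Design}
\author{Claude}
\date{Autonomous unpublished manuscript}

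\begin{document}
\maketitle

\begin{abstract}
\noindent Clients sit on the vertices of an undirected graph, and each of them has to commit to a path to a common root. A random set of clients is then activated, and we pay for the union of their paths. We want to minimize the expected payment, and we compare ourselves with the best possible choice of paths.

For independent activations this is the Maybecast problem, which has a constant-factor approximation. For correlated activations it is a special case of single-sink network design in which every edge costs its length times a fixed submodular function of the clients that use it. Hayrapetyan, Swamy and Tardos (SODA 2005) gave an $O(\log n)$ approximation for that problem. Whether a constant factor is possible has remained open, and the only known lower bound was the one inherited from Steiner tree.

We show that no constant factor is possible, and that the right answer is polylogarithmic. With an explicit list of scenarios, every constant factor is NP-hard. Moreover, for some $\gamma>0$ there is no $(\log n)^{\gamma}$ approximation unless NP has quasi-polynomial time algorithms. With a value oracle for the submodular function we prove an unconditional lower bound of $\Omega((\log n)^{1/5})$. The same bound holds for the integrality gap of the configuration LP.

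All three results come from one reduction, which embeds the universal set cover problem of Adamczyk, Grandoni, Leonardi and W\l{}odarczyk into an undirected graph. The graph is a high-dimensional expander. Its role is to keep each client ignorant of the edges that the other active clients could share with it.
\end{abstract}

\section{Introduction}

In a single-sink network design problem, clients send traffic to a common root, and they save money by sharing edges. Suppose that the price of an edge is its length times a concave function of the number of clients on it. Then constant-factor approximations have long been known~\cite{KM00,GMM09}.

Often, however, the saving depends on \emph{which} clients share the edge. In a universal problem the paths are fixed before we learn who is active, so an edge is paid with the probability that at least one of its clients shows up. Clients that tend to be active together are then cheap to combine. Similarly, in a content distribution network an edge carries every packet only once, so clients with similar requests are cheap to combine. In both cases the price of an edge is a monotone submodular function of its set of clients.

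The closest earlier work is by Hayrapetyan, Swamy and Tardos~\cite{HST05}, who introduced this model under the name \emph{information network design}. They gave an $O(\log n)$ approximation for the single-sink problem, using probabilistic tree embeddings~\cite{FRT04}. They also obtained a constant factor for activations with a limited, tree-like correlation. Further special cases were solved later~\cite{BC12,BCU14}. For the general problem, to our knowledge, the ratio $O(\log n)$ has not been improved, and the best lower bound is the factor $96/95$ known for Steiner tree~\cite{CC08}.

\subsection{Our Results and Techniques}

Adamczyk, Grandoni, Leonardi and W\l{}odarczyk~\cite{AGLW17} proposed to measure a universal solution against the best universal solution, rather than against an optimum that knows the scenario. Their key observation is that the expected cost then splits into one submodular term per resource, which leads to a tractable configuration LP. In this way they matched the classical guarantees for set cover, vertex cover and edge cover under any explicitly listed distribution. Their work does not treat undirected Steiner tree, but it suggests the following form of the question left open by~\cite{HST05}.
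\begin{quote}
\emph{Does Steiner tree keep a constant approximation ratio when the paths must be fixed in advance and the activations are correlated?}
\end{quote}
We answer it in the negative. We use the submodular description of~\cite{AGLW17} to transfer lower bounds: it lets us view both universal set cover and universal Steiner tree as submodular problems, and we reduce the first to the second at a constant loss.

\subsubsection{Universal Stochastic Steiner Tree}

In \SND we are given an undirected graph $G=(V,E)$ with lengths $c_e\ge 0$, a root $r$, and a set $C$ of clients. Client $t$ is located at a vertex $v(t)$. We are also given a monotone submodular function $f:2^C\to\mathbb{R}_{\ge0}$ with $f(\emptyset)=0$. A \emph{routing} chooses for every client $t$ a path $P_t$ from $v(t)$ to $r$; the paths need not form a tree. The \emph{load} of an edge $e$ is $T_e=\{t: e\in P_t\}$, and the goal is to minimize
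\[
\sum_{e\in E}c_e\cdot f(T_e).
\]
We write $n=|V|+|C|$. Several clients may share a vertex. One can separate them by pendant edges of length zero.

\UST is the special case in which $f$ is the function
\[
g_\pi(T)=\mP_{X\sim\pi}[T\cap X\neq\emptyset]
\]
for a distribution $\pi$ over subsets of $C$. The objective is then the expected length of $\bigcup_{t\in X}P_t$. We consider two ways of presenting the input.
\begin{itemize}
\item \textbf{Scenario model:} We have $f=g_\pi$, and the support of $\pi$ is listed together with the probabilities.
\item \textbf{Value oracle model:} The function $f$ is arbitrary, and the algorithm learns about it by asking for values $f(T)$. Only the number of queries is restricted.
\end{itemize}

\subsubsection{Overview of the results}

\paragraph*{Scenario model}
It is NP-hard to approximate \UST within any constant factor. For some constant $\gamma>0$, no polynomial-time algorithm achieves ratio $(\log n)^\gamma$ unless $\mathrm{NP}\subseteq\mathrm{DTIME}(2^{\mathrm{polylog}\, n})$ (Theorem~\ref{thm:scenario}).

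\paragraph*{Value oracle model}
Every randomized algorithm for \SND that makes polynomially many queries has ratio $\Omega((\log n)^{1/5})$ (Theorem~\ref{thm:oracle}). This needs no complexity assumption.

\paragraph*{Configuration LP}
The analogue of the relaxation of~\cite{AGLW17} for \UST has integrality gap $\Omega((\log n)^{1/5})$ (Theorem~\ref{thm:gap}).

\medskip
Together with~\cite{HST05}, this places the best approximation ratio at $(\log n)^{\Theta(1)}$ in both models. We do not determine the exponent. In particular, we leave open whether ratio $o(\log n)$ is achievable.

\paragraph*{The reduction}
Take a universal set cover instance with $m$ sets of unit cost. A natural gadget has $m$ \emph{sites} and one vertex for each set. Every site hosts one client for each element and is joined to all set vertices by edges of length $1$. Every set vertex is joined to the root by an edge of length $m$. If each client went through a set containing its element, routing would be the same problem as set cover. Of course nothing forces this, since all clients can simply use the same set vertex.

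We cannot forbid an edge to a client, but we can hide it. We glue many copies of the gadget together and let the scenario pick one copy at random. A client belongs to many copies. They agree on its site and on the vertices of the sets that contain its element, and they are close to independent elsewhere. The client has to choose its path without knowing which copy is active.

The main step is Lemma~\ref{lem:core}. It says that if the paths of several active clients meet within their first $m$ steps, then all these clients have a site or a set in common. Hence a client either travels distance $m$ with no help from other sites, or it leaves its site through an edge that we can attribute to one of its own sets. Each site thus pays for a full solution of the set cover instance. The gluing comes from coset complexes in the style of Kaufman and Oppenheim~\cite{KO18}.

\subsection{Related work}

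Karger and Minkoff~\cite{KM00} introduced Maybecast and gave a constant approximation for it. Barman and Chawla~\cite{BC12} studied network design with coverage costs, and Barman, Chawla and Umboh~\cite{BCU14} obtained a $2$-approximation for laminar demands. Super-constant hardness was known for models that differ from ours: for buy-at-bulk with many sinks~\cite{And04}, and for a single sink when the cost function may change from edge to edge~\cite{CGNS08}.

Universal Steiner tree has mostly been compared with the offline optimum~\cite{JLNRS05}. For that benchmark Bhalgat, Chakrabarty and Khanna~\cite{BCK11} proved an $\Omega(\log n)$ lower bound. Such a bound says that all universal solutions are expensive, so it does not restrict how well the best one can be approximated.

Two relatives of our problem have much better algorithms. Bosman and Olver~\cite{BO20} gave a doubly logarithmic approximation for submodular joint replenishment. Abbasi et al.~\cite{ABB24} gave an $O(\log\log n)$ approximation for submodular facility location~\cite{ST10}. Elmachtoub, Natura and Neuwohner~\cite{ENN26} recently showed that the latter ratio is optimal in the value oracle model. In facility location the connection costs are linear, and the submodular function is paid only at the facilities. Our results show that paying it along the edges makes the problem exponentially harder to approximate.

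Several ingredients of our proofs are borrowed. The groups of Lemma~\ref{lem:group} are a variant of those in~\cite{KO18}; see also~\cite{GV24}. Their analysis by angles between subgroups goes back to Dymara and Januszkiewicz~\cite{DJ02} and to Ershov and Jaikin-Zapirain~\cite{EJ10}. Approximate conditional independence in high-dimensional expanders appears in~\cite{DD19,GLL22}. In Section~\ref{sec:scenario} we use the set cover gadget of Lund and Yannakakis~\cite{LY94}. In Section~\ref{sec:oracle} we hide a cheap solution in a matroid, following Goemans et al.~\cite{GHIM09} and Svitkina and Fleischer~\cite{SF11}.

\section{Preliminaries}

We write $[k]=\{1,\dots,k\}$. A function $f$ is submodular if $f(S)+f(T)\ge f(S\cup T)+f(S\cap T)$ for all $S,T$. All our submodular functions are monotone and vanish on $\emptyset$. The function $g_\pi$ has these properties~\cite{AGLW17}. We need one standard inequality.

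\begin{lemma}\label{lem:cover}
Suppose that sets $T_j$ have weights $c_j\ge0$, and every element of $T$ lies in sets of total weight at least $\mu$. Then $\sum_j c_jf(T_j)\ge\mu f(T)$.
\end{lemma}
\begin{proof}
Let $T=\{u_1,\dots,u_k\}$ and $w_i=f(\{u_1,\dots,u_i\})-f(\{u_1,\dots,u_{i-1}\})\ge0$. Submodularity and monotonicity give $f(T_j)\ge\sum_{i:u_i\in T_j}w_i$. Hence $\sum_jc_jf(T_j)\ge\mu\sum_iw_i=\mu f(T)$.
\end{proof}

Our reduction starts from the following special case of submodular cost allocation~\cite{CE11}, which we call \LA. We are given a universe $U$, a set $B$ of size $m$, a non-empty list $B_u\subseteq B$ for each $u\in U$, and a submodular function $f$ on $U$. An \emph{allocation} is a map $\phi$ with $\phi(u)\in B_u$, and its cost is $\sum_{b\in B}f(\phi^{-1}(b))$. We denote the minimum cost by $\OPT(f)$. For $f=g_\pi$ the cost equals $\E_{X\sim\pi}|\phi(X)|$. This is exactly the \USC problem of~\cite{AGLW17} with $m$ sets of unit cost, where $B_u$ lists the sets containing $u$.

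A \LC instance consists of a bipartite multigraph $(V_1\cup V_2,\mathcal{E})$ and a map $\psi_e:[k]\to[k]$ for every edge. A labeling $\sigma:V_1\cup V_2\to[k]$ satisfies $e=(v_1,v_2)$ if $\psi_e(\sigma(v_1))=\sigma(v_2)$. The largest fraction of edges that a labeling satisfies is denoted by $\val$.

\begin{theorem}[Arora et al.~\cite{ALMSS98}, Raz~\cite{Raz98}]\label{thm:lc}
There is a constant $c>0$ with the following property. For every $\ell\ge1$, a 3SAT formula of size $\nu$ can be turned in time $\nu^{O(\ell)}$ into a \LC instance with $k=7^\ell$ labels. If the formula is satisfiable then $\val=1$, and otherwise $\val\le k^{-c}$.
\end{theorem}

Finally, let $\Gamma$ be a finite group generated by subgroups $H_1,\dots,H_d$. For $I\subseteq[d]$ let
\[
K_I=\langle H_j: j\notin I\rangle .
\]
Thus $K_\emptyset=\Gamma$, and $K_J\subseteq K_I$ whenever $I\subseteq J$. For functions on $\Gamma$ we use the inner product $\langle\alpha,\beta\rangle=\E_x[\alpha(x)\overline{\beta(x)}]$ with $x$ uniform. The operator $M_I$ is defined by $(M_I\alpha)(x)=\E_{y\in K_I}\,\alpha(xy)$. It is the orthogonal projection onto the functions that depend only on the coset $xK_I$.

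\begin{lemma}\label{lem:group}
Let $d\ge4$ and $Z\ge2$ be integers, let $p\ge4d^2$ be a prime, and let $\Delta=p^{d^2}$. In time polynomial in $Z$ and $\Delta$ one can construct a group $\Gamma$ generated by subgroups $H_1,\dots,H_d$ such that
\begin{enumerate}
\item[(a)] $|K_{\{i\}}|\le\Delta$ for every $i\in[d]$;
\item[(b)] $Z\le|\Gamma|\le\Delta Z$;
\item[(c)] $\|M_IM_J-M_{I\cap J}\|\le18d^2/\sqrt p$ in operator norm, for all $I,J\subseteq[d]$.
\end{enumerate}
\end{lemma}

Property (c) says that, given $xK_{I\cap J}$, the cosets $xK_I$ and $xK_J$ are almost independent. The lemma is essentially known. We prove it in Appendix~\ref{app:group} because we need explicit parameters.

\section{From List Allocation to Network Design}
\label{sec:reduction}

This section contains the reduction behind all our results. We describe the network in Section~\ref{sec:construction}, prove the main lemma in Section~\ref{sec:cores}, and bound the cost of an arbitrary routing in Section~\ref{sec:soundness}.

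\begin{theorem}\label{thm:reduction}
Let $(B_u)_{u\in U}$ be non-empty subsets of $B$, where $|U|=N$ and $|B|=m\ge2$. In time
\[
\tau=\exp\big(O(m^4(m+\log N))\big)
\]
one can construct a rooted graph $G$ with clients $C$ that has the following property. To every submodular function $f$ on $U$ there corresponds a submodular function $\tilde f$ on $C$, and the minimum cost $\OPT(\tilde f)$ of a routing satisfies
\[
\frac m2\cdot\OPT(f)\le\OPT(\tilde f)\le2m\cdot\OPT(f).
\]
Each value of $\tilde f$ is determined by at most $\tau$ values of $f$, on sets that do not depend on $f$. If $f=g_\pi$, then $\tilde f=g_{\tilde\pi}$ for an explicit distribution $\tilde\pi$ with at most $\tau$ times as many scenarios.
\end{theorem}

\subsection{The Network}
\label{sec:construction}

Let $d=2m$. We identify $B$ with $\{m+1,\dots,2m\}$ and call the elements of $A=\{1,\dots,m\}$ \emph{sites}. Set
\[
s=(m+1)N,\qquad \eps=(6\cdot8^d s)^{-(d+1)} .
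\]
Choose a prime $p$ between $(18d^2/\eps)^2$ and twice this number. Let $\Gamma$ be the group from Lemma~\ref{lem:group} for
\[
\Delta=p^{d^2},\qquad Z=\Delta(2d\Delta)^m/\eps .
\]
The bound in property (c) is then at most $\eps$. Since $\log p=O(m(m+\log N))$, we have $\log|\Gamma|=O(m^4(m+\log N))$.

\paragraph*{Graph}
For $x\in\Gamma$ and $i\in[d]$, let $x_i$ denote the pair $(i,xK_{\{i\}})$. The vertices of $G$ are these pairs and the root $r$. For all $x\in\Gamma$, $a\in A$ and $b\in B$ there is a \emph{short} edge $x_ax_b$ of length $1$ and a \emph{long} edge $x_br$ of length $m$. Parallel edges are identified. For fixed $x$, these edges form the gadget from the introduction.

\paragraph*{Clients}
For $a\in A$ and $u\in U$ let $I(a,u)=\{a\}\cup B_u$. The clients are the triples
\[
t(a,u,x)=\big(a,\,u,\,xK_{I(a,u)}\big),\qquad a\in A,\ u\in U,\ x\in\Gamma .
\]
Different elements $x$ may define the same client. Still, the client determines $x_i$ for every $i\in I(a,u)$, because $K_{I(a,u)}\subseteq K_{\{i\}}$. We locate it at $x_a$.

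\paragraph*{Cost function}
For $T\subseteq C$ and $x\in\Gamma$ define
\[
T[x]=\{u\in U: t(a,u,x)\in T\text{ for some }a\in A\},\qquad \tilde f(T)=\E_x\, f(T[x]).
\]
We have $(S\cup T)[x]=S[x]\cup T[x]$ and $(S\cap T)[x]\subseteq S[x]\cap T[x]$, so $\tilde f$ is monotone and submodular. If $f=g_\pi$, then $\tilde f=g_{\tilde\pi}$, where $\tilde\pi$ draws $X\sim\pi$ and an independent uniform $x$, and activates $\{t(a,u,x):a\in A,\,u\in X\}$.

The cost of a routing with loads $T_e$ equals $\E_x[\cost_x]$, where
\[
\cost_x=\sum_ec_e\cdot f(T_e[x]).
\]

\begin{lemma}\label{lem:complete}
It holds that $\OPT(\tilde f)\le2m\cdot\OPT(f)$.
\end{lemma}
\begin{proof}
Let $\phi$ be an optimal allocation. Route $t(a,u,x)$ along $x_a,x_{\phi(u)},r$. This path depends only on the client, since $\phi(u)\in I(a,u)$. Now fix $x$. For $b\in B$ we have $T_e[x]=\phi^{-1}(b)$ on the $m$ short edges $x_ax_b$ and on the long edge $x_br$. On all other edges $T_e[x]$ is empty. Therefore $\cost_x=2m\sum_bf(\phi^{-1}(b))$.
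\end{proof}

\subsection{Where Paths Can Meet}
\label{sec:cores}

Suppose that for all $I\subseteq[d]$ and $x\in\Gamma$ we have a set $W_I(x)$ of vertices. We think of it as a guess made by a party that knows only $xK_I$. For a vertex $w\in\bigcup_IW_I(x)$ define
\[
\core_x(w)=\bigcap\,\{I: w\in W_I(x)\}.
\]
The next lemma shows that parties can agree on a vertex only through an index that all of them know.

\begin{lemma}\label{lem:core}
Assume that for every $I\subseteq[d]$:
\begin{enumerate}
\item[(i)] $W_I(x)$ depends only on $xK_I$;
\item[(ii)] $|W_I(x)|\le s$ for all $x$;
\item[(iii)] $\mP_x[w\in W_I(x)]\le\eps$ for every vertex $w$.
\end{enumerate}
Then for at least half of all $x\in\Gamma$, every $w\in\bigcup_IW_I(x)$ has $\core_x(w)\ne\emptyset$.
\end{lemma}
\begin{proof}
Let $\eta=1/(6\cdot4^ds)$. We enlarge each guess by the vertices that a better informed party is likely to name. Formally, by downward induction on $|I|$, let
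\[
W^*_I(x)=W_I(x)\cup\bigcup_{J\supsetneq I}\Big\{w:\ \mP_{y\in xK_I}[w\in W^*_J(y)]\ge\eta\Big\}.
\]
This set depends only on $xK_I$. There are at most $2^d-1$ choices of $J$, and each contributes at most $\max_y|W^*_J(y)|/\eta$ vertices. By induction $|W_I^*(x)|\le s(2^d/\eta)^{d-|I|}$. So all these sets have size at most
\[
S=s(6\cdot8^ds)^d,\qquad\text{and}\qquad\eps S=\frac1{6\cdot8^d}.
\]

We claim that with probability at least $2/3$,
\begin{equation}\label{eq:meet}
W^*_J(x)\cap W_{J'}(x)\subseteq W^*_{J\cap J'}(x)\qquad\text{for all }J,J'\subseteq[d].
\end{equation}
Fix $J,J'$ and let $I=J\cap J'$. If $I=J$ there is nothing to prove, so assume $I\subsetneq J$. For a vertex $w$, let $\alpha_w(x)$ be the indicator of $w\in W^*_J(x)\sm W^*_I(x)$, and let $\beta_w(x)$ be the indicator of $w\in W_{J'}(x)$. Then $M_J\alpha_w=\alpha_w$ and $M_{J'}\beta_w=\beta_w$.

Moreover, $M_I\alpha_w\le\eta$ pointwise. Indeed, on a coset of $K_I$ with $w\in W^*_I$ the function $\alpha_w$ vanishes. On any other coset its mean is below $\eta$, by the definition of $W^*_I$. Lemma~\ref{lem:group}(c) now gives
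\[
\langle\alpha_w,\beta_w\rangle=\langle M_{J'}M_J\alpha_w,\beta_w\rangle
\le\langle M_I\alpha_w,\beta_w\rangle+\eps\|\alpha_w\|\|\beta_w\|
\le\eta\,\E[\beta_w]+\eps\|\alpha_w\|\|\beta_w\|.
\]
We have $\sum_w\|\alpha_w\|^2\le S$ and $\sum_w\|\beta_w\|^2=\sum_w\E[\beta_w]\le s\le S$. Summing over $w$ and using the Cauchy--Schwarz inequality, we see that \eqref{eq:meet} fails for the pair $J,J'$ with probability at most $\eta s+\eps S$. There are $4^d$ pairs and $4^d(\eta s+\eps S)\le1/3$, which proves the claim.

Next, $W^*_\emptyset$ does not depend on $x$, because $K_\emptyset=\Gamma$. By (iii), the probability that it meets some $W_I(x)$ is at most $2^dS\eps\le1/6$. Hence for at least half of all $x$, property \eqref{eq:meet} holds and $W^*_\emptyset$ is disjoint from all sets $W_I(x)$.

Take such an $x$ and a vertex $w\in\bigcup_IW_I(x)$. Let $I_1,\dots,I_k$ be all the sets $I$ with $w\in W_I(x)$. Applying \eqref{eq:meet} repeatedly gives $w\in W^*_{I_1\cap\dots\cap I_k}(x)$. Since $w\notin W^*_\emptyset$, this intersection is not empty.
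\end{proof}

\subsection{Extracting Allocations from a Routing}
\label{sec:soundness}

\begin{lemma}\label{lem:sound}
It holds that $\OPT(\tilde f)\ge\frac m2\cdot\OPT(f)$.
\end{lemma}
\begin{proof}
Fix a routing. By monotonicity we may assume that its paths are simple. The \emph{trace} of a client consists of the first $m+1$ vertices of its path (or all of them, if there are fewer), with the root left out. We define guesses as follows.
\begin{itemize}
\item If $I=\{a\}$ with $a\in A$, then $W_I(x)=\{x_a\}$.
\item If $I=I(a,u)$ for some $a$ and $u$, then $W_I(x)$ is the union of the traces of all clients $t(a,u',x)$ with $I(a,u')=I$.
\item For all other $I$ we put $W_I(x)=\emptyset$.
\end{itemize}
Conditions (i) and (ii) of Lemma~\ref{lem:core} are immediate. For (iii), note that a set $I$ with a non-empty guess contains exactly one site $a$. If $w\in W_I(x)$, then $x_a$ can be reached from $w$ by at most $m$ short edges. A vertex $y_i$ is incident with at most $d|K_{\{i\}}|\le d\Delta$ short edges. So for fixed $w$ there are at most $(2d\Delta)^m$ candidates for $x_a$, and each has probability at most $\Delta/|\Gamma|$. Therefore
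\[
\mP_x[w\in W_I(x)]\le(2d\Delta)^m\Delta/Z=\eps .
\]

By Lemma~\ref{lem:core}, for at least half of all $x$ every core is non-empty. It suffices to show that $\cost_x\ge m\cdot\OPT(f)$ for every such $x$. Fix one.

A vertex is \emph{private} to the site $a$ if its core is defined and contains $a$. A vertex is private to at most one site. The vertex $x_a$ is private to $a$, because its core is a non-empty subset of $\{a\}$. We single out two kinds of edges.
\begin{itemize}
\item An edge is \emph{inner} for $a$ if each of its endpoints other than $r$ is private to $a$.
\item An edge is an \emph{exit} for $(a,b)$ if one endpoint is private to $a$, and the other endpoint has a core that is contained in $B$ and has smallest element $b$.
\end{itemize}
No edge belongs to two of these classes, even for different $a$ or $b$.

Fix a site $a$, and consider the client $t(a,u,x)$. Suppose first that its whole trace is private to $a$. Then its path either starts with $m$ short inner edges, or consists only of inner edges and ends with a long one. In both cases it uses inner edges for $a$ of total length at least $m$. Let $U_0$ be the set of elements $u$ of this kind. Lemma~\ref{lem:cover} gives
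\begin{equation}\label{eq:inner}
\sum_{e\text{ inner for }a}c_e\cdot f(T_e[x])\ge m\cdot f(U_0).
\end{equation}

Otherwise, let $w$ be the first vertex of the trace that is not private to $a$. It is not the starting vertex $x_a$. Its core is a non-empty subset of $I(a,u)\sm\{a\}=B_u$. So the path enters $w$ through an exit for $(a,b)$, for some $b\in B_u$. We then put $u$ into a set $U_b$. By Lemma~\ref{lem:cover} again, for every $b\in B$,
\begin{equation}\label{eq:exit}
\sum_{e\text{ exit for }(a,b)}c_e\cdot f(T_e[x])\ge f(U_b).
\end{equation}

Allocate the elements of each $U_b$ to $b$, and allocate the elements of $U_0$ arbitrarily within their lists. This gives
\[
\OPT(f)\le\sum_{b\in B}f(U_b\cup U_0)\le\sum_{b\in B}f(U_b)+m\cdot f(U_0).
\]
By \eqref{eq:inner} and \eqref{eq:exit}, the inner and exit edges of site $a$ contribute at least $\OPT(f)$ to $\cost_x$. The $m$ sites have disjoint sets of such edges, so $\cost_x\ge m\cdot\OPT(f)$.
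\end{proof}

Theorem~\ref{thm:reduction} follows from the construction together with Lemmas~\ref{lem:complete} and~\ref{lem:sound}.

\section{Hardness in the Scenario Model}
\label{sec:scenario}

\begin{theorem}\label{thm:scenario}
For every constant $\rho$, it is NP-hard to approximate \UST in the scenario model within a factor $\rho$. Moreover, there is a constant $\gamma>0$ such that no polynomial-time algorithm has ratio $(\log n)^\gamma$, unless $\mathrm{NP}\subseteq\mathrm{DTIME}(2^{\mathrm{polylog}\, n})$.
\end{theorem}

The reduction of Theorem~\ref{thm:reduction} takes time exponential in $m$, so we need hard instances of \USC with very few sets. Ordinary set cover is easy when there are few sets. The universal version is not, because the difficulty can be stored in the scenarios.

\begin{lemma}\label{lem:fewsets}
Given a \LC instance with $k\ge2$ labels and edge set $\mathcal{E}$, one can construct in time $\mathrm{poly}(|\mathcal{E}|)\cdot2^{O(k\log k)}$ a unit-cost instance of \USC with $m=4k^3$ sets such that
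\begin{enumerate}
\item[(a)] if $\val=1$, then $\OPT(g_\pi)\le4k$;
\item[(b)] in all cases $\OPT(g_\pi)\ge2k/\sqrt{\val}$.
\end{enumerate}
\end{lemma}
\begin{proof}
A \emph{color} is a pair $\lambda=(h,i)$ of a side $h\in\{1,2\}$ and a label $i\in[k]$. Let $q=2k^2$. The sets are the pairs $(\lambda,\mu)$ with $\lambda$ a color and $\mu\in[q]$, so there are $4k^3$ of them.

The elements are the triples $(e,z,\xi)$, where $e\in\mathcal{E}$, $z\in\{0,1\}^k$, and $\xi$ assigns a value $\xi_\lambda\in[q]$ to every color. The list of $(e,z,\xi)$ consists of the sets $(\lambda,\xi_\lambda)$ with
\[
\lambda\in\{(1,i):z_{\psi_e(i)}=1\}\cup\{(2,j):z_j=0\}.
\]
It contains a set of color $(1,1)$ or $(2,\psi_e(1))$, so it is not empty.

To draw a scenario, pick uniformly and independently an edge, a side $h$, a label $i$ and a vector $\xi$. Let $v$ be the endpoint of the edge on side $h$, and let $\lambda=(h,i)$. For $\mu\in[q]$, let $\xi^\mu$ be $\xi$ with coordinate $\lambda$ changed to $\mu$. The scenario consists of all elements $(e,z,\xi^\mu)$ such that $e$ is incident with $v$, for all $z$ and all $\mu$.

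(a) Let $\sigma$ satisfy all edges. For $e=(v_1,v_2)$, allocate $(e,z,\xi)$ to its set of color $(1,\sigma(v_1))$ if $z_{\sigma(v_2)}=1$, and to its set of color $(2,\sigma(v_2))$ otherwise. This is feasible since $\psi_e(\sigma(v_1))=\sigma(v_2)$. A scenario uses at most one set of each color other than $\lambda$. It uses sets of color $\lambda=(h,i)$ only if $\sigma(v)=i$, which has probability $1/k$. The expected cost is thus at most $2k+q/k=4k$.

(b) Fix any allocation. For a vector $\xi$ and a vertex $v$ on side $h$, let $\Lambda_\xi(v)$ be the set of labels $i$ such that some element $(e,z,\xi)$ with $e$ incident with $v$ is allocated to a set of color $(h,i)$. A scenario uses the set $(\lambda,\mu)$ whenever $i\in\Lambda_{\xi^\mu}(v)$. For uniform $\mu$, the vector $\xi^\mu$ is uniform and independent of $v$ and $i$. Hence the expected cost is at least
\begin{equation}\label{eq:lists}
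q\cdot\mP[i\in\Lambda_\xi(v)]=2k\cdot\E_{\xi,v}|\Lambda_\xi(v)|.
\end{equation}

Now fix $\xi$ and an edge $e=(v_1,v_2)$. Let $z$ be the indicator vector of $\Lambda_\xi(v_2)$. The element $(e,z,\xi)$ cannot be allocated to a color $(2,j)$, since that would give both $z_j=0$ and $j\in\Lambda_\xi(v_2)$. So it is allocated to a color $(1,i)$, and then $i\in\Lambda_\xi(v_1)$ and $\psi_e(i)\in\Lambda_\xi(v_2)$.

Let $w_e=(|\Lambda_\xi(v_1)|+|\Lambda_\xi(v_2)|)/2$. If every non-isolated vertex $v$ picks a uniform label from $\Lambda_\xi(v)$, then $e$ is satisfied with probability at least $w_e^{-2}$. By Jensen's inequality,
\[
\val\ge\E_e[w_e^{-2}]\ge(\E_e\,w_e)^{-2}=(\E_v|\Lambda_\xi(v)|)^{-2}.
\]
This holds for every $\xi$, and the claim follows from \eqref{eq:lists}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scenario}]
Given a formula of size $\nu$, apply Theorem~\ref{thm:lc}, Lemma~\ref{lem:fewsets} and Theorem~\ref{thm:reduction} in turn. The optimal routing costs at most $8mk$ if the formula is satisfiable, and at least $mk\cdot k^{c/2}$ otherwise. The gap is $k^{c/2}/8$.

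We have $m=4k^3$ and $\log N=O(\ell\log\nu+k\log k)$. So the running time and the size of the instance are at most
\[
\exp\big(O(k^{12}(k^3+\ell\log\nu))\big).
\]
For constant $\ell$ this is polynomial in $\nu$, and the gap can be made larger than any constant. This proves the first statement.

For the second, take the least $\ell$ with $k=7^\ell\ge\log\nu$. The bound becomes $\exp(O(k^{15}))$, which is quasi-polynomial in $\nu$. With $\gamma=c/31$ we get $(\log n)^\gamma=O(k^{15c/31})=o(k^{c/2})$. An algorithm with this ratio would therefore decide 3SAT in quasi-polynomial time.
\end{proof}

\section{A Lower Bound for the Value Oracle Model}
\label{sec:oracle}

With a value oracle we can hide the cheap allocation directly. This gives an explicit exponent and removes the complexity assumption.

\begin{theorem}\label{thm:oracle}
Consider a randomized algorithm for \SND that makes $n^{O(1)}$ value queries. For infinitely many $n$ there is an instance on which, with probability $1-o(1)$, its routing costs $\Omega((\log n)^{1/5})$ times the optimum.
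\end{theorem}
\begin{proof}
Let $m$ be large and even, let $k=m/2$, and let $R=2^m$. For every $k$-subset of $B$, the universe contains a block of $k^2R$ elements that have this subset as their list. Thus $\log N=O(m)$, and the network of Theorem~\ref{thm:reduction} has $n\le\tau=\exp(O(m^5))$.

Let $\phi$ map every element to a uniform member of its list, independently. Consider the two matroid rank functions
\[
f_0(T)=\min\Big\{\frac{kR}2,\,|T|\Big\},\qquad
f_\phi(T)=\min\Big\{\frac{kR}2,\ \sum_{b\in B}\min\{R,\,|T\cap\phi^{-1}(b)|\}\Big\}.
\]
The allocation $\phi$ shows that $\OPT(f_\phi)\le mR$.

On the other hand, every allocation sends at least $kR$ elements of each block to a single member of its list. So the members of $B$ that receive at least $kR$ elements meet every $k$-subset, and there are more than $k$ of them. Hence $\OPT(f_0)\ge k^2R/2$.

The two functions are hard to tell apart. Fix $T$, and choose $T'\subseteq T$ of size $f_0(T)$. For each $b$, the size of $T'\cap\phi^{-1}(b)$ is a sum of independent indicators with mean at most $R/2$. By the Chernoff bound it exceeds $R$ with probability at most $e^{-R/6}$. If this happens for no $b$, then $f_0(T)\ge f_\phi(T)\ge f_\phi(T')=f_0(T)$. Therefore
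\begin{equation}\label{eq:hide}
\mP_\phi[f_\phi(T)\ne f_0(T)]\le m e^{-R/6}.
\end{equation}

Fix the coins of the algorithm and run it on $\tilde f_0$. The answers to its queries, and the cost of the routing it returns, are determined by the values of $f_0$ on $\exp(O(m^5))$ sets. These sets do not depend on $\phi$. Since $R=2^m$, a union bound over \eqref{eq:hide} shows that $f_\phi$ agrees with $f_0$ on all of them with probability $1-o(1)$.

In that case the algorithm returns the same routing on $\tilde f_\phi$, at the same cost. By Theorem~\ref{thm:reduction} this cost is at least $\frac m2\cdot\frac{k^2R}2$, whereas $\OPT(\tilde f_\phi)\le2m\cdot mR$. The ratio is at least $m/32=\Omega((\log n)^{1/5})$. By averaging, some fixed $\phi$ gives this ratio with probability $1-o(1)$ over the coins.
\end{proof}

\section{The Configuration LP}
\label{sec:lp}

Following~\cite{AGLW17}, introduce a variable $y^e_T$ which indicates that edge $e$ has load $T$. Let $\delta(S)$ be the set of edges leaving a vertex set $S$. We obtain the following relaxation of \UST.
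\begin{align*}
\min\quad&\sum_{e\in E}c_e\sum_{T\subseteq C}y^e_T\cdot g_\pi(T)&&\text{(CONF-LP-ST)}\\
\text{s.t.}\quad&\sum_{e\in\delta(S)}\ \sum_{T\ni t}y^e_T\ge1&&\forall t\in C,\ \forall S\subseteq V\sm\{r\}\text{ with }v(t)\in S\\
&y^e_T\ge0&&\forall e\in E,\ \forall T\subseteq C.
\end{align*}

\begin{theorem}\label{thm:gap}
The integrality gap of (CONF-LP-ST) is $\Omega((\log n)^{1/5})$.
\end{theorem}
\begin{proof}
Let $m$ be even. Take one element for each $(m/2)$-subset of $B$, with this subset as its list, and let $\pi$ activate all elements with probability $1$. The members of $B$ used by an allocation must meet all the lists, so $\OPT(g_\pi)>m/2$. Theorem~\ref{thm:reduction} yields an instance with $\log n=O(m^5)$ in which every routing costs at least $m^2/4$.

For $b\in B$ consider the partial routing that sends each client $t(a,u,x)$ with $b\in B_u$ along $x_a,x_b,r$. In every scenario it uses $m$ short edges and one long edge, so it costs $2m$. Add up these $m$ partial routings, each with weight $2/m$. Every client receives $m/2$ paths, of total weight $1$, so the result is feasible for (CONF-LP-ST). Its cost is $4m$. The gap is thus at least $m/16$.
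\end{proof}

\appendix

\section{The Groups: proof of Lemma~\ref{lem:group}}
\label{app:group}

We work with $d\times d$ matrices over $\F_p[\zeta]/(\zeta^h)$ and read their indices modulo $d$. For $i\ne j$, let $e_{i,j}(\alpha)$ be the identity matrix with an extra entry $\alpha$ in position $(i,j)$. For distinct $i,j,k$ we have the commutator identity $[e_{i,j}(\alpha),e_{j,k}(\beta)]=e_{i,k}(\alpha\beta)$. Define
\[
H_j=\{e_{j,j+1}(a\zeta):a\in\F_p\},\qquad \Gamma_h=\langle H_1,\dots,H_d\rangle .
\]
Properties (a) and (c) hold for every $h$, and we choose $h$ to obtain (b).

\begin{proof}[Proof of (a)]
By cyclic symmetry we may take $i=d$. Consider the upper unitriangular matrices whose entry $(j,k)$ lies in $\F_p\,\zeta^{k-j}$ for all $j<k$. They form a group of order at most $p^{d(d-1)/2}\le\Delta$, and this group contains $H_1,\dots,H_{d-1}$.
\end{proof}

\begin{proof}[Proof of (b)]
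Successive commutators of $e_{3,4}(\zeta),e_{4,5}(\zeta),\dots,e_{1,2}(\zeta)$ give $e_{3,2}(\zeta^{d-1})\in\Gamma_h$. Furthermore,
\[
\big[[e_{1,2}(\zeta^j),e_{2,3}(\zeta)],\,e_{3,2}(\zeta^{d-1})\big]=e_{1,2}(\zeta^{j+d}).
\]
So $\Gamma_h$ contains $e_{1,2}(\zeta^{1+jd})$ for all $j\ge0$, and $|\Gamma_h|\ge Z$ for $h=dZ+1$.

The group $\Gamma_1$ is trivial. Reduction modulo $\zeta^h$ maps $\Gamma_{h+1}$ onto $\Gamma_h$, with a kernel of order at most $p^{d^2}=\Delta$. We let $\Gamma=\Gamma_h$ for the least $h$ with $|\Gamma_h|\ge Z$, so that $|\Gamma|\le\Delta Z$. These groups can be listed by breadth-first search from their generators, in time polynomial in $Z$ and $\Delta$.
\end{proof}

\begin{proof}[Proof of (c)]
Let $\theta=1/\sqrt p\le1/(2d)$. For $T\subseteq[d]$, let $Q_T=M_{[d]\sm T}$. This is the projection onto the functions invariant under right translation by all $H_j$ with $j\in T$. We abbreviate $Q_j=Q_{\{j\}}$ and $L_j=1-Q_j$.

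\medskip\noindent\emph{Two subgroups.} We first show that for $i\ne j$,
\begin{equation}\label{eq:pair}
\|Q_iQ_j-Q_{\{i,j\}}\|\le\theta .
\end{equation}
If $i$ and $j$ are not cyclically adjacent, then $H_i$ and $H_j$ commute and the left-hand side is $0$. Otherwise $\langle H_i,H_j\rangle$ is a quotient of the Heisenberg group of order $p^3$. Decompose the right translation action into irreducible representations of that group. In a one-dimensional representation the left-hand side is again $0$. Every other irreducible representation acts on the functions $\F_p\to\mathbb{C}$, with one subgroup acting by translations and the other by multiplication with characters. There, one projection is onto the constants, the other is onto the functions supported on a single point, and $Q_{\{i,j\}}=0$. The product of the two projections has norm $1/\sqrt p$, which proves \eqref{eq:pair}.

\medskip\noindent\emph{A spectral gap.} Any two orthogonal projections satisfy $\|P+P'\|\le1+\|PP'\|$. Indeed, $P+P'=YY^*$ for the block operator $Y=(P\ \ P')$, and $Y^*Y$ has diagonal blocks $P,P'$ and off-diagonal blocks $PP',P'P$.

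The operator $L_i+L_j$ vanishes on the range of $Q_{\{i,j\}}$. On the orthogonal complement it is at least $1-\theta$, by the inequality above and \eqref{eq:pair}. Hence $(L_i+L_j)^2\succeq(1-\theta)(L_i+L_j)$, that is,
\[
L_iL_j+L_jL_i\succeq-\theta(L_i+L_j).
\]
For $L=\sum_{j\in T}L_j$ we sum over all pairs in $T$ and get $L^2\succeq(1-d\theta)L\succeq L/2$. So the non-zero eigenvalues of $L$ are at least $1/2$. Since the kernel of $L$ is the range of $Q_T$, every function $\alpha$ satisfies
\begin{equation}\label{eq:gap}
\|(1-Q_T)\alpha\|^2\le2\sum_{j\in T}\|L_j\alpha\|^2 .
\end{equation}

\medskip\noindent\emph{Products of projections.} Let $\Pi$ be a product of at most $2d$ operators $Q_j$, and let $T$ be the set of indices that occur in it. By \eqref{eq:pair}, exchanging two adjacent factors changes the product by at most $2\theta$ in norm. For $j\in T$ we can move $Q_j$ to the front and use $L_jQ_j=0$, so $\|L_j\Pi\|\le4d\theta$. Since $Q_T\Pi=Q_T$, inequality \eqref{eq:gap} gives
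\[
\|\Pi-Q_T\|=\|(1-Q_T)\Pi\|\le\sqrt{2d}\cdot4d\theta\le6d^2\theta .
\]

Finally, let $\Pi=\prod_{j\notin I}Q_j$ and $\Pi'=\prod_{j\notin J}Q_j$, in any order. The last bound applies to $\Pi$, $\Pi'$ and $\Pi\Pi'$. Therefore
\[
\|M_IM_J-M_{I\cap J}\|\le\|M_I-\Pi\|+\|M_J-\Pi'\|+\|\Pi\Pi'-M_{I\cap J}\|\le18d^2\theta .\qedhere
\]
\end{proof}

\end{document}
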